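\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The Einstein equations below $L^2$ curvature]
{Local Regularity for the Einstein Vacuum Equations Below the $L^2$ Curvature Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth maximal data for the $(3+1)$ dimensional Einstein vacuum equations which are small in $H^s\times H^{s-1}$ have a smooth development for unit time, and remain small, whenever $s>\frac{243}{130}$. In particular $s=\frac{15}{8}$ is allowed. As a consequence, the local time of existence for large maximal data is controlled by the $L^p$ norm of the curvature for $p>\frac{195}{106}$. The exponent in the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel is therefore not sharp. The proof combines Tataru's Strichartz estimates with loss and an angularly truncated normal form.
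\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the amount of regularity needed to control solutions of the Einstein vacuum equations in $(3+1)$ dimensions:
\begin{equation}\label{EVE}
\Ric(\mathbf g)=0,\qquad \mathbf g=-N^2dt^2+g_{ij}(dx^i+X^idt)(dx^j+X^jdt).
\end{equation}
The Cauchy data are the metric $g$ and the second fundamental form $k$ of the slice $t=0$. We use maximal slices and harmonic coordinates on each slice:
\begin{equation}\label{gauge}
\tr_gk=0,\qquad V^i:=g^{ab}\Gamma^i_{ab}=0 .
\end{equation}
On a maximal slice the constraint equations read
\begin{equation}\label{constraints}
R(g)=|k|^2,\qquad \dv_gk=0 .
\end{equation}
The equations are invariant under $(g,k)\rightsquigarrow(g(\lambda\,\cdot),\lambda k(\lambda\,\cdot))$, which preserves $\dot H^{s}\times\dot H^{s-1}$ for $s=s_c=\frac32$. We ask for which $s$ the size of the data in $H^s\times H^{s-1}$ determines how long the solution stays smooth.

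For semilinear equations in high dimensions such questions have a complete answer. Sterbenz \cite{St} showed that in six or more space dimensions, generic quadratic derivative wave equations can be solved globally for small data in the scale invariant $\ell^1$ Besov space. The main obstacle there is the $Low\times High$ interaction of nearly parallel waves. In low dimensions this interaction is strong enough to cause ill-posedness above scaling, and further progress depends on the structure of the equation.

For quasilinear equations in three dimensions, energy estimates give $s>\frac52$ \cite{HKM}. Strichartz estimates with loss, due to Bahouri--Chemin \cite{BC} and Tataru \cite{Ta}, lower this to $s>\frac{13}{6}$. The range $s>2$ was reached by Klainerman--Rodnianski \cite{KR} for \eqref{EVE} and by Smith--Tataru \cite{SmT} in general; see also \cite{Wa}. It is optimal for general equations \cite{Li}, and for \eqref{EVE} in wave coordinates \cite{EL}. The best result for \eqref{EVE} has been the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS}, localized in \cite{Cz}, which is the case $s=2$.

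The proof in \cite{KRS} rests on a parametrix built from null hypersurfaces, and $L^2$ curvature is the least that keeps these hypersurfaces regular. For this reason its authors conjectured that the theorem is sharp, and that no well-posedness result holds for $s<2$. Luk and Moschidis \cite[Problem 2.1(1)]{LM} ask, for $s\geqslant \frac32$, whether small $H^s$ data can fail to remain small for unit time. We show that for maximal data this does not happen in a range of $s$ extending below $2$.

Our argument uses no optical functions. Its main step is an energy estimate which needs only $g\in L^2_tC_x^{3/5+}$ in place of $\partial g\in L^1_tL^\infty_x$. In the gauge \eqref{gauge}, the quadratic interaction of two gravitational waves vanishes to second order in the angle $\vartheta$ between them. Thus the part of $g$ at frequency $\nu$ is harmless at angles $\vartheta\leqslant\nu^{-1/5}$. At larger angles we divide by the resonance function, which is of size at least $\nu\vartheta^2$. This creates new terms of the same kind in which $\nu$ is replaced by a higher frequency, and we control them recursively. The required bound on $g$ then follows from Strichartz estimates with loss, which allow for caustics.

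The closest precedent for this strategy is the work of Ai, Ifrim and Tataru \cite{AIT} on the time-like minimal surface equation, where normal forms give improved energy estimates that tolerate losses in the Strichartz estimates. See also \cite{MR}. Normal forms go back to Shatah \cite{Sh}. Frequency envelopes, and the idea of removing $Low\times High$ terms one frequency at a time, come from Tao \cite{Tao}. The angular decomposition we use is of the kind found in \cite[Section 8]{St}.

We call $(g,k)$ \emph{admissible} if it is a smooth solution of \eqref{constraints} on $\R^3$ with $\tr_gk=0$, $g-e\in L^6$ and $\partial g,k\in H^\infty$. Here $e$ is the Euclidean metric, and $\mathbf m$ will denote the Minkowski metric.

\begin{thm}[Existence below $H^2$]\label{main}
Let $\frac{243}{130}<s\leqslant2$. There is an $\epsilon_0>0$ with the following property. Let $(g,k)$ be admissible data, written in harmonic coordinates, with
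\begin{equation}\label{small}
\|(\partial g,k)\|_{H^{s-1}}\leqslant\epsilon_0 .
\end{equation}
Then \eqref{EVE}--\eqref{gauge} has a smooth solution on $[0,1]\times\R^3$ with these data. It satisfies $|\mathbf g-\mathbf m|\leqslant C\epsilon_0$, and for every $m\geqslant s-1$,
\begin{equation}\label{mainbound}
\sup_{0\leqslant t\leqslant1}\|(\partial g,k)(t)\|_{H^m}\leqslant C_m\|(\partial g,k)(0)\|_{H^m}.
\end{equation}
\end{thm}

Admissible data obeying \eqref{small} can always be put in harmonic coordinates, at the cost of a constant factor (Section \ref{sec:loc}). Localizing gives a geometric statement with no smallness assumption.

\begin{thm}[Bounded $L^p$ curvature]\label{Lp}
Let $\frac{195}{106}<p\leqslant2$ and $s=\frac72-\frac3p$. Let $(\Sigma,g,k)$ be a smooth, complete, maximal vacuum data set with
\[
\|\Ric(g)\|_{L^p}+\|\nabla k\|_{L^p}\leqslant\Lambda,\qquad \operatorname{vol}B(x,\rho)\geqslant\Lambda^{-1}\rho^3\quad(x\in\Sigma,\ \rho\leqslant1).
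\]
There are $T,C>0$, depending only on $p$ and $\Lambda$, such that every point of $\Sigma$ is the origin of a chart $[0,T]\times B_T$ in the maximal globally hyperbolic development, with $\{t=0\}\subset\Sigma$, in which
\[
|\mathbf g-\mathbf m|\leqslant\tfrac1{100},\qquad \sup_{0\leqslant t\leqslant T}\|(\partial g,k)(t)\|_{H^{s-1}(B_T)}\leqslant C .
\]
\end{thm}

Like the theorem of \cite{KRS}, these are statements about the lifespan and size of smooth solutions. We do not prove uniqueness or continuous dependence for rough solutions. We also do not reach $s_c$, and we do not expect our exponent to be optimal.

\section{Preliminary Notation}

We write $\partial$ for the spatial gradient, $D=-i\partial$, and $\|\cdot\|_q$ for the norm of $L^q(\R^3)$. Fix a radial bump function $\varphi$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For dyadic $\lambda\geqslant 1$ let $P_{\leqslant\lambda}=\varphi(D/\lambda)$ and $P_\lambda=P_{\leqslant\lambda}-P_{\leqslant\lambda/2}$, with $P_1=P_{\leqslant1}$. We write $f_\lambda=P_\lambda f$, and $\widetilde P_\lambda$ for a smooth cutoff to a much wider annulus. We set $\|f\|_{C^{-\beta}}=\sup_\lambda\lambda^{-\beta}\|f_\lambda\|_\infty$.

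Given $s$, fix $r$ and then $\delta>0$ so that
\begin{equation}\label{param}
\tfrac{113}{130}<r<\min(s-1,\tfrac78),\qquad \beta:=\tfrac25-10\delta>\tfrac{33}{26}-r .
\end{equation}
This is possible because $\frac{33}{26}-\frac{113}{130}=\frac25$. Note that $\delta<10^{-3}$. We also set $\gamma=\frac15+\delta$ and $K=2^{30}$.

We use the product law
\begin{equation}\label{prodlaw}
\dot H^a\cdot\dot H^{a'}\subset\dot H^{a+a'-3/2}\qquad(a,a'<\tfrac32,\ a+a'>0).
\end{equation}
The algebra $\dot B^{3/2}_{2,1}\subset L^\infty$ multiplies $\dot H^a$ for $|a|<\frac32$, and $\|f\|_{\dot B^{3/2}_{2,1}}\lesssim\|\partial f\|_{H^r}$ for $f\in L^6$.

The unknowns are grouped as
\[
G=(g,N,X),\qquad u=(\partial g,k),\qquad U=(\partial G,k).
\]
The symbol $\phi(G)$ denotes a smooth function of $G$, and $\cQ$ denotes a sum of terms $\phi(G)\,U\,U$. In the gauge \eqref{gauge} the Einstein equations consist of \eqref{constraints} and
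\begin{gather}
(\partial_t-\mathcal L_X)g=-2Nk,\qquad(\partial_t-\mathcal L_X)k_{ij}=-\nabla_i\nabla_jN+N(R_{ij}-2k_{ic}k^c_j),\label{evol}\\
\Delta_gN=N|k|^2,\qquad \Delta_g(X^i)=2k^{ia}\partial_aN-2Nk^{ab}\Gamma^i_{ab},\label{ell}
\end{gather}
with $N-1,X\in L^6$. Here $\Delta_g$ is the scalar Laplacian. When $V=0$ it equals $g^{ab}\partial_a\partial_b$, and
\begin{equation}\label{ricci}
\begin{split}
R_{ij}=-\tfrac12g^{ab}\partial_a\partial_bg_{ij}+\tfrac12g^{ab}g^{cd}\big(&\partial_ag_{ic}\partial_bg_{jd}-\partial_ag_{ic}\partial_dg_{jb}+\partial_ag_{ic}\partial_jg_{bd}\\
&+\partial_ig_{ac}\partial_bg_{jd}-\tfrac12\partial_ig_{ac}\partial_jg_{bd}\big).
\end{split}
\end{equation}

\begin{lem}[Classical local existence]\label{classical}
Admissible data in harmonic coordinates with $|g-e|\leqslant\frac14$ have a smooth development in the gauge \eqref{gauge}, with $U\in C^1([0,T];H^\infty)$, for a time $T$ depending only on $\|u(0)\|_{H^3}$.
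\end{lem}

\begin{proof}
This is the argument of Andersson and Moncrief \cite{AM}, which we recall for $\R^3$. For general $(g,k)$, solve \eqref{ell} in $\dot H^1$ by the Lax--Milgram lemma; the sources lie in $L^1\cap L^2\subset\dot H^{-1}$. The maximum principle gives $N>0$, and $u\in H^m$ with $m\geqslant3$ gives $\partial(N,X)\in H^{m+1}$. Let $A=\tr_gk$, and in \eqref{evol} replace $\Ric$ by $\Ric-\frac12\mathcal L_Vg+Ak$. The result is a quasilinear wave system in which the derivatives of $N$ and $X$ are lower order terms. The usual energy iteration solves it and propagates $H^\infty$ regularity.

Put $F=R+A^2-|k|^2-\dv V$ and $J=\nabla A-2\dv k$. Then
\[
(\partial_t-X\cdot\partial)A=NF,\qquad(\partial_t-X\cdot\partial)V=NJ+A\nabla N .
\]
The contracted Bianchi identity for $\mathbf g$ gives $(\partial_t-X\cdot\partial)(F,J)=N\Delta_g(A,V)$, up to terms linear in $F$, $J$, $A$, $V$, $\partial A$ and $\partial V$. This is a homogeneous linear wave system with zero data. Hence $A$, $V$, $F$ and $J$ vanish.
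\end{proof}

\section{Multipliers and Function Spaces}

Except in Section \ref{sec:loc}, we consider a solution as in Lemma \ref{classical} on $[0,T]$, $T\leqslant1$, such that
\begin{equation}\label{boot}
\|u\|_{L^\infty H^r}\leqslant\epsilon,\qquad\|u\|_{L^2C^{-\beta}}\leqslant1 ,
\end{equation}
where $\epsilon$ is a small constant depending only on $r$ and $\delta$. We set
\[
\bb=\bb(t)=1+\|u(t)\|_{C^{-\beta}},\qquad d_\lambda=\min(\lambda^\beta\bb,\lambda^{2/3}).
\]
Thus $\int_0^T\bb^2\,dt\leqslant4$.

\begin{lem}[Lapse and shift]\label{lapse}
For $Y=(N-1,X)$ one has
\[
\|\partial Y\|_{H^{6/5}}+\|\partial\partial_tY\|_{H^{1/5}}\lesssim\epsilon,\qquad\|\partial Y\|_2\lesssim\|u\|_2 .
\]
In particular $|\mathbf g-\mathbf m|+\|U\|_{H^r}\lesssim\epsilon$ and $\|(U,\partial_tY)\|_{C^{-\beta}}\lesssim\bb$.
\end{lem}

\begin{proof}
Since $g-e$ is small in $\dot B^{3/2}_{2,1}$, we have $\|\partial^2f\|_{\dot H^a}\lesssim\|\Delta_gf\|_{\dot H^a}$ for $-1\leqslant a\leqslant\frac15$. By \eqref{prodlaw}, $H^r\cdot H^r\subset\dot H^{-1}\cap\dot H^{1/5}$ and $L^2\cdot\dot H^{1/2}\subset\dot H^{-1}$. Apply this to the first equation in \eqref{ell}, absorbing the term $(N-1)|k|^2$, and then to the second. This gives the bounds for $\partial Y$.

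By \eqref{evol}, $\|\partial_tu\|_{\dot H^{a-1}}\lesssim\epsilon$ for $0\leqslant a\leqslant r$. Differentiate \eqref{ell} in time. The terms $\phi(G)U\partial_tu$, $\phi(G)U\partial U$ and $\phi(G)UUU$ lie in $\dot H^{2a-5/2}$ for $a=\frac34$ and $a=\frac{17}{20}$, that is, in $\dot H^{-1}\cap\dot H^{-4/5}$. The remaining terms $\phi(G)U\partial\partial_tY$ and $\cQ\,\partial_tY$ are absorbed because $U$ is small in $\dot H^{1/2}$. The last assertion follows from Bernstein's inequality, as $\beta>\frac3{10}$.
\end{proof}

Fix $M>1$. Implicit constants may depend on $M$, but $\epsilon$ does not. An \emph{envelope} is a positive sequence $c_\lambda$ such that $\lambda^rc_\lambda$ is nonincreasing, $\lambda^Mc_\lambda$ is nondecreasing, and $\|U_\lambda\|_2\leqslant c_\lambda$ at the times under consideration. The sequence $\lambda^{-r}$ is always an envelope. In the next two definitions the bounds are required for every envelope.

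A function $f$ is \emph{tame} if $\|f_\lambda\|_2\lesssim c_\lambda$ and $\|f_\lambda\|_\infty\lesssim\lambda^\beta\bb$ for all $\lambda$. Then $\|P_{\leqslant\lambda}f\|_\infty\lesssim d_\lambda$ by Bernstein's inequality. A function $z$ is \emph{minor} at frequency $\lambda$, written $z\equiv0$, if
\begin{equation}\label{minor}
\|z\|_2\lesssim\lambda^{-1}d_\lambda c_\lambda,\qquad\|z\|_\infty\lesssim\lambda^{-2\delta}\bb^2 .
\end{equation}

\begin{lem}[Products]\label{products}
Let $f$ and $f'$ be tame.
\begin{enumerate}
\item The function $\phi(G)f$ is tame, and
\begin{equation}\label{coef}
\|\partial_{t,x}P_{\leqslant\kappa}\phi(G)\|_\infty\lesssim\kappa^\beta\bb,\qquad\|P_{>\kappa}\phi(G)\|_\infty\lesssim\kappa^{-1}d_\kappa .
\end{equation}
\item One has $\lambda^{-1}P_\lambda(ff')\equiv0$. In particular $\lambda^{-1}P_\lambda\cQ\equiv0$.
\item If $a(D)$ is a multiplier of order zero adapted to $|\xi|\sim\lambda$, then $[a(D),\phi(G)]f\equiv0$.
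\end{enumerate}
\end{lem}

\begin{proof}
Write $\phi(G)$ as the telescoping sum of $\phi(P_{\leqslant\nu}G)-\phi(P_{\leqslant\nu/2}G)$. The $j$th derivatives of the $\nu$th term are $O(\nu^{j-1}c_\nu)$ in $L^2$. Hence $\|P_\lambda\phi(G)\|_2\lesssim\lambda^{-1}c_\lambda$ for $\lambda>1$. Separating the low frequencies of $\phi=\phi(G)$ from the rest, we get
\begin{align*}
\|P_\lambda(\phi f)\|_2&\lesssim\|\widetilde P_\lambda f\|_2+\textstyle\sum_{\nu\gtrsim\lambda}\nu^{-1}c_\nu\|P_{\lesssim\nu}f\|_\infty,\\
\|P_\lambda(\phi f)\|_\infty&\lesssim\|\widetilde P_\lambda f\|_\infty+\lambda^{3/2}\textstyle\sum_{\nu\gtrsim\lambda}\nu^{-1-r}\|P_{\lesssim\nu}f\|_\infty .
\end{align*}
So multiplication by $\phi(G)$ preserves both tameness and $C^{-\beta}$. Since $\partial_tg$ has the form $\phi(G)U$, (1) follows from the chain rule and Lemma \ref{lapse}.

For (2), $\|P_\lambda(ff')\|_2\lesssim\sum_{\nu\gtrsim\lambda}d_\nu c_\nu\lesssim d_\lambda c_\lambda$. In $L^\infty$, the terms with both frequencies $\lesssim\lambda$ are $O(\lambda^{2\beta}\bb^2)$. For the others take $q=3.1$. By Bernstein's inequality and interpolation they are bounded by
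\[
\lambda^{3/q}\sum_{\nu\sim\nu'\gg\lambda}\|f_\nu\|_{2q}\|f'_{\nu'}\|_{2q}\lesssim\lambda^{3/q}\,\bb^2\sum_\nu\nu^{2(\beta(q-1)-r)/q}.
\]
The sum converges because $\beta(q-1)<0.84<r$, and $3/q<1-2\delta$.

For (3), the commutator with $P_{\ll\lambda}\phi$ has norm $O(\lambda^{-1}d_\lambda)$ on $L^2$ and on $L^\infty$, and it acts on $\widetilde P_\lambda f$. The terms containing $P_{\gtrsim\lambda}\phi$ are estimated as in (2), because $\partial\phi$ is tame.
\end{proof}

It follows from \eqref{coef} that $\phi(G)$ is H\"older continuous in $x$ of order $1-\beta$, with constant $O(\bb)$. The left side of the next estimate is unchanged when constants are subtracted from $\phi$ and $\phi'$, so we also have
\begin{equation}\label{CET}
\|P_{\leqslant\kappa}(\phi\phi')-P_{\leqslant\kappa}\phi\,P_{\leqslant\kappa}\phi'\|_\infty\lesssim\kappa^{2\beta-2}\bb^2 .
\end{equation}

All our symbols depend smoothly on $G$ near $(e,1,0)$. Expanding in a Fourier series in $G$, we write them as rapidly convergent sums $a=\sum_n\phi_n(G)a_n$, with $a_n$ independent of $G$. In the corresponding operators the \emph{coefficients} $\phi_n(G)$ always stand on the left. Our estimates use finitely many derivatives of $\phi_n$, so they may be proved one term at a time. We write $a^{\leqslant\kappa}$ and $a^\nu$ when $\phi_n(G)$ is replaced by $P_{\leqslant\kappa}\phi_n(G)$ and $P_\nu\phi_n(G)$.

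Next we consider bilinear operators with input frequencies $|\xi_1|\sim\nu$ and $|\xi_2|\sim\mu$, where $\nu\leqslant\mu$, and output frequency $\xi_3=\xi_1+\xi_2$ of size $\lambda$. Put
\[
\lambda_*=\min(\nu,\lambda),\qquad\Theta=\frac{\xi_1\times\xi_2}{\lambda_*\mu}=\frac{\xi_3\times\xi_2}{\lambda_*\mu}.
\]
For $0<\vartheta\leqslant1$, let $S_\vartheta$ be the class of symbols
\[
a(G,\xi_1/\nu,\xi_2/\mu,\xi_3/\lambda,\Theta/\vartheta),
\]
where $a$ is smooth with uniform bounds, and is supported where the three frequency arguments have size $\sim1$ and the last argument is $O(1)$. We write $S=S_1$. The \emph{norm} of a bilinear operator is the larger of its norms $L^\infty\times L^2\to L^2$ and $L^2\times L^\infty\to L^2$.

\begin{lem}[Multiplier boundedness]\label{mult}
Operators with symbol in $S_\vartheta$ have norm $O(1)$, uniformly in $\nu,\mu,\lambda$ and $\vartheta$.
\end{lem}

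\begin{proof}
We may assume that the symbol is independent of $G$. The sine of the angle between any two of the $\xi_j$ is $O(|\Theta|)$. Decompose frequency space into double cones of aperture $\vartheta$. Only triples of neighboring cones contribute. On each triple the symbol is smooth on the scale of the boxes $|\xi_j|\times\vartheta|\xi_j|\times\vartheta|\xi_j|$, if we use the first formula for $\Theta$ when $\lambda_*=\nu$ and the second otherwise. So the associated trilinear form has an $L^1$ kernel. Apply H\"older's inequality on each triple, and sum by the Cauchy--Schwarz inequality and the orthogonality of the two $L^2$ factors.
\end{proof}

\section{Structure of the Einstein Equations}

For a symmetric tensor $h$, let $\Pi(g,\xi)h$ be the unique tensor which differs from $h$ by a term $\xi_iY_j+\xi_jY_i$ and is annihilated by $\xi^\sharp=g^{-1}\xi$. Let $\PP=\Pi(e,D)$. It applies the Leray projection to each index, and it annihilates $\partial_iY_j+\partial_jY_i$. Also $\Pi(g,\xi)\Pi(e,\xi)=\Pi(g,\xi)$.

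For $\lambda\geqslant K$ we define the half waves and their symbols by
\[
w_\lambda^\pm=\PP k_\lambda\pm\tfrac i2L\,\PP g_\lambda,\qquad L=(|\xi|_g)^{\leqslant\lambda/K}(G,D),\qquad\tau^\pm=\pm N|\xi|_g-X\cdot\xi .
\]
We abbreviate $w_\lambda=w_\lambda^+$, so that $w_\lambda^-=\overline{w_\lambda}$. Clearly $\|w_\lambda\|_2\lesssim c_\lambda$ and $\|w_\lambda\|_\infty\lesssim d_\lambda$.

\begin{lem}[Reduction to half waves]\label{half}
For $\lambda\geqslant K$ one has $\partial N_\lambda\equiv0$, $\partial X_\lambda\equiv0$, and
\begin{gather}
k_\lambda\equiv\tfrac12\sum_\pm\Pi(g,D)w^\pm_\lambda,\qquad\partial_ag_\lambda\equiv\sum_\pm\pm\Big(\frac{\xi_a}{|\xi|_g}\Pi\Big)(g,D)w_\lambda^\pm,\label{rep}\\
(\partial_t-X\cdot\partial)g_\lambda\equiv-2Nk_\lambda,\qquad\lambda^{-1}\big((\partial_t-X\cdot\partial)k_\lambda+\tfrac12N\Delta_gg_\lambda\big)\equiv0,\label{crude0}\\
\lambda^{-1}\big(\partial_t+i\tau^\pm(G,D)\big)w_\lambda^\pm\equiv0 .\label{crude}
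\end{gather}
Moreover $\|\partial(N,X)\|_\infty\lesssim\bb^2$ and $\|\partial_{t,x}w_\lambda\|_\infty\lesssim\lambda d_\lambda$.
\end{lem}

\begin{proof}
Let $Y$ be $N$, $X^i$ or $\log\det g$. By \eqref{ell}, \eqref{ricci} and \eqref{constraints} we have $\partial_a(g^{ab}\partial_bY)=\cQ$. Lemma \ref{products} gives $\lambda^{-1}g^{ab}\partial_a\partial_bY_\lambda\equiv0$. For $q=2,\infty$ we have $\|\partial^2Y_\lambda\|_q\lesssim\|\Delta Y_\lambda\|_q$, and $|g-e|$ is small. Hence $\partial Y_\lambda\equiv0$. Summing in $\lambda$ bounds $\partial(N,X)$.

The harmonic condition says that $g^{ab}\partial_ag_{bj}=\frac12\partial_j\log\det g$. This and $\dv_gk=0$ give
\[
g^{ab}\partial_a(g_\lambda)_{bj}\equiv0,\qquad\lambda^{-1}g^{ab}\partial_a(k_\lambda)_{bj}\equiv0 .
\]
Now $(1-\Pi(g,\xi))h$ is a smooth linear function of $h(\xi^\sharp,\cdot)$. By Lemma \ref{products}(3), symbols may be composed modulo minor terms, and by \eqref{coef} their coefficients may be truncated. Therefore $h\equiv\Pi(g,D)\PP h$ for $h=k_\lambda$ and $h=\lambda g_\lambda$, which proves \eqref{rep}. The same rules applied to \eqref{evol} give \eqref{crude0} and \eqref{crude}; note that $\partial_t\phi(g)$ is tame. The last bound follows from \eqref{crude} by applying $\widetilde P_\lambda$ and Bernstein's inequality.
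\end{proof}

For signs $\iota_1,\iota_2$, the resonance function is
\[
\Omega=\tau^{\iota_1}(\xi_1)+\tau^{\iota_2}(\xi_2)-\tau^+(\xi_3)=N\big(\iota_1|\xi_1|_g+\iota_2|\xi_2|_g-|\xi_3|_g\big).
\]
A matrix valued symbol $n\in S$ is \emph{null} if
\begin{equation}\label{null}
n=\textstyle\sum_{i,j}\Theta_i\Theta_j\,n^{ij}+\nu^{-1}\Omega\,n^0,\qquad n^{ij},n^0\in S .
\end{equation}
A \emph{null form} $\cB$ is the bilinear operator with symbol $n^{\leqslant\nu}$.

For any two of the three frequencies, $\xi_i/|\xi_i|$ equals a multiple of $\xi_j/|\xi_j|$ plus a term linear in $\Theta$, with coefficients in $S$. This has the following consequence.
\begin{itemize}
\item[$(*)$] One factor $\Theta$ is gained whenever a frequency is contracted by $g^{-1}$ with a tensor $\Pi(g,\xi_j)h$, and whenever a frequency carries a free index to which $\Pi(e,\xi_3)$ is applied.
\end{itemize}

\begin{lem}[Differentiated coefficients are null]\label{coefnull}
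Let $a(G,\xi)$ be a scalar symbol of order zero which depends on $g$ only through $|\xi|_g$. Let $K\leqslant\nu\leqslant\mu/100$, $\sigma\in S$ and $j\in\{2,3\}$. Then the operator
\[
f\longmapsto\iint e^{ix\cdot\xi_3}\,\sigma(G,\xi_1,\xi_2)\;\nu\,\widehat{a^\nu}(\xi_1,\xi_j)\,\widehat f(\xi_2)\,d\xi_1d\xi_2
\]
equals $\sum_\pm\cB^\pm(w_\nu^\pm,f)$, up to an operator of norm $O(\nu^{-2\delta}\bb^2)$ on $L^2$. The $\cB^\pm$ are null forms for either sign $\iota_2$. If $a$ does not involve $N$ or $X$, the same is true with $\partial_ta^\nu$ in place of $\nu a^\nu$.
\end{lem}

\begin{proof}
By the chain rule and Lemmas \ref{products} and \ref{half},
\begin{equation}\label{chain}
\nu P_\nu\phi(G)\equiv\partial_g\phi(G)\,\nu g_\nu,\qquad\partial_tP_\nu\phi(g)\equiv\partial_g\phi(g)(X\cdot\partial g_\nu-2Nk_\nu).
\end{equation}
Insert \eqref{rep}. Minor terms contribute $O(\nu^{-2\delta}\bb^2)$. The kernel of $\sigma$ is integrable and lives at scales $\lesssim\nu^{-1}$. So functions of $G$ can be moved to the left and truncated at the cost $\nu^{\beta-1}\bb\cdot\nu^\beta\bb$. The resulting symbol contains the factor $\partial_ga(G,\xi_j)[\Pi(g,\xi_1)h]$. This is a multiple of $(\Pi(g,\xi_1)h)(\xi_j^\sharp,\xi_j^\sharp)$, which is null by $(*)$.
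\end{proof}

Let
\[
H_\lambda=(\tau^+)^{\leqslant\lambda/K}(G,D)\widetilde P_\lambda .
\]

\begin{prop}[Null structure]\label{structure}
Let $\lambda,\lambda'\geqslant K$ with $\frac14\leqslant\lambda'/\lambda\leqslant4$, and let $H$ be $H_{\lambda'}$ or $H_{\lambda'}^*$. Then
\begin{equation}\label{weq}
(\partial_t+iH)w_\lambda=\sum\cB(w_\nu^{\iota_1},w_\mu^{\iota_2})+\mathcal R,\qquad\|\mathcal R\|_2\lesssim\bb^2c_\lambda .
\end{equation}
The sum is over signs and over $K\leqslant\nu\leqslant\mu$ with $\mu\gtrsim\lambda$. Each $\cB$ is a null form with output frequency $\sim\lambda$, and the symbols are bounded uniformly with all derivatives. If $\nu\leqslant\mu/K$ then $\frac14\leqslant\mu/\lambda\leqslant4$.
\end{prop}

\begin{proof}
We write $\simeq0$ for expressions of the form on the right of \eqref{weq}. Put $g'=\PP g_\lambda$, $k'=\PP k_\lambda$ and $T_a=a^{\leqslant\lambda/K}(G,D)$.

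\emph{Step 1: Quadratic terms.} Consider $\PP P_\lambda(\phi(G)U_\nu U_\mu)$ with $\nu\leqslant\mu$. The terms with $\mu\ll\lambda$ sum to $O(\lambda^{-1}c_\lambda\cdot\lambda^{2\beta}\bb^2)$ in $L^2$. The terms with $\nu<K$ are also remainders. In the others we substitute \eqref{rep}, commute the coefficients with $\PP P_\lambda$, and truncate them. The errors are
\[
O(\nu^{-2\delta}\bb^2c_\mu),\qquad O(\nu^\beta\mu^{\beta-1}\bb^2c_\mu),\qquad O(\lambda^{\beta-1}\nu^\beta\bb^2c_\mu),\qquad O(\nu^{2\beta-1}\bb^2c_\mu).
\]
They come from a minor low factor, a minor high factor, the commutator, and the truncation. Their sum is $O(\bb^2c_\lambda)$. In particular, quadratic terms containing $\partial N$ or $\partial X$ are remainders.

It remains to inspect the symbols. By $(*)$, the last four quadratic terms in \eqref{ricci} each contain two factors of $\Theta$. The first quadratic term combines with $-2k_{ic}k_j^c$ to give a multiple of
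\[
\iota_1\iota_2|\xi_1|_g|\xi_2|_g-g^{-1}(\xi_1,\xi_2)=\frac{\Omega}{2N}\big(\iota_1|\xi_1|_g+\iota_2|\xi_2|_g+|\xi_3|_g\big),
\]
divided by $|\xi_1|_g|\xi_2|_g$. This is of the form $\nu^{-1}\Omega\,n^0$. So the quadratic terms in \eqref{evol} are $\simeq0$.

\emph{Step 2: Principal terms.} Let $a^{ij}=Ng^{ij}$, and decompose $\PP P_\lambda(a^{ij}\partial_i\partial_jg)$ according to the frequency $\nu$ of $a^{ij}$. The terms with $\nu>\lambda/K$ are treated as in Step 1, using \eqref{chain}. They are null because both derivatives are contracted with the range of $\Pi$. The terms with $\nu\leqslant\lambda/K$ give $-T_{N|\xi|_g^2}g'$ plus commutators. These commutators are $\simeq0$ by Lemma \ref{coefnull} and \eqref{rep}, or trivially if $\nu<K$.

In $X\cdot\partial g$, $X\cdot\partial k$ and $Nk$, the commutators are controlled by $\|\partial(N,X)\|_\infty\lesssim\bb^2$, and the high frequencies of $\partial(N,X)$ are minor. The term $\partial_i\partial_jN$ is annihilated by $\PP$. In $g_{ja}\partial_iX^a+g_{ia}\partial_jX^a$, the only part not covered by these remarks is the one where $g$ has frequency $\ll\lambda$. There we write
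\[
P_{\ll\lambda}g_{ja}\,\partial_i\widetilde P_\lambda X^a=\partial_i(P_{\ll\lambda}g_{ja}\,\widetilde P_\lambda X^a)-\partial_iP_{\ll\lambda}g_{ja}\,\widetilde P_\lambda X^a .
\]
After symmetrization the first term is annihilated by $\PP$. The second is $O(\lambda^{2\beta-2}\bb^2c_\lambda)$ in $L^2$. We conclude that
\begin{align*}
F_1&:=(\partial_t-T_X\cdot\partial)k'-\tfrac12T_{N|\xi|_g^2}g'\simeq0,\\
F_2&:=(\partial_t-T_X\cdot\partial)g'+2T_Nk'=O_{L^2}(\lambda^{-1}\bb^2c_\lambda).
\end{align*}

\emph{Step 3: Diagonalization.} We have the identity
\begin{align*}
(\partial_t+iH_\lambda)w_\lambda={}&F_1+\tfrac i2LF_2+i(T_{N|\xi|_g}-LT_N)k'\\
&+\tfrac12(T_{N|\xi|_g^2}-T_{N|\xi|_g}L)g'+\tfrac i2(\partial_tL+[L,T_X\cdot\partial])g'.
\end{align*}
In each composition, move the multipliers to the right and combine the coefficients using \eqref{CET}. Commutators with $N$ or $X$ are remainders. What is left consists of $\partial_tL$ and commutators of multipliers with $L$, and these are covered by Lemma \ref{coefnull}. That lemma also applies to $H_\lambda^*-H_\lambda$ and to $H_\lambda-H_{\lambda'}$.
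\end{proof}

\section{Strichartz Estimates}

We use the following theorem of Tataru, stated in scale invariant form.

\begin{lem}[Strichartz estimates for $C^2$ type metrics \cite{Ta}]\label{tataru}
Let $\tilde{\mathbf g}$ be a metric on $J\times\R^3$, uniformly close to $\mathbf m$, with $|J|\,\|\partial_{t,x}^2\tilde{\mathbf g}\|_{L^1L^\infty}\lesssim1$. If $2<q<\infty$ and $\frac1q+\frac1{\tilde q}=\frac12$, then
\[
\||D|^{-2/q}\partial_{t,x}f\|_{L^qL^{\tilde q}}\lesssim\|\partial_{t,x}f\|_{L^\infty L^2}+\|\tilde{\mathbf g}^{\alpha\alpha'}\partial_\alpha\partial_{\alpha'}f\|_{L^1L^2}.
\]
\end{lem}

The passage to rougher metrics is by subdivision of the time interval, as in \cite{BC,Ta}.

\begin{lem}[Strichartz estimates with loss]\label{strich}
If $c_\lambda$ is an envelope on $[0,T]$, then for every $\eta>0$,
\[
\|u_\lambda\|_{L^2L^\infty}\lesssim_\eta\lambda^{\frac{33}{26}+\eta}c_\lambda .
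\]
\end{lem}

\begin{proof}
We may assume $\lambda$ is large. Put $\kappa=\lambda^{10/13}$. Extend $G$ to be even and $2T$-periodic in time, and let $\tilde G$ be the mollification of $P_{\leqslant\kappa}G$ in time at scale $\kappa^{-1}$. Let $\tilde{\mathbf g}$ be the corresponding metric. By \eqref{coef}, on $[0,T]$,
\[
\lambda\|G-\tilde G\|_{L^1L^\infty}+\|\partial_{t,x}\tilde{\mathbf g}\|_{L^1L^\infty}\lesssim\lambda^{7/13},\qquad\|\partial^2_{t,x}\tilde{\mathbf g}\|_{L^1L^\infty}\lesssim\lambda^{14/13}.
\]
By \eqref{crude0},
\[
(\partial_t-\tilde X\cdot\partial)g_\lambda+2\tilde Nk_\lambda=f_1,\qquad(\partial_t-\tilde X\cdot\partial)k_\lambda+\tfrac12\tilde N\tilde g^{ab}\partial_a\partial_bg_\lambda=f_2,
\]
with $\|(\partial f_1,f_2)\|_{L^1L^2}\lesssim\lambda^{7/13}c_\lambda$. Divide $[0,T]$ into $O(\lambda^{7/13})$ intervals $J$ of length at most $\lambda^{-7/13}$, on each of which
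\[
\|\partial_{t,x}\tilde{\mathbf g}\|_{L^1L^\infty}\leqslant1,\qquad\|\partial^2_{t,x}\tilde{\mathbf g}\|_{L^1L^\infty}\leqslant\lambda^{7/13},\qquad\|(\partial f_1,f_2)\|_{L^1L^2}\leqslant c_\lambda .
\]
On $J$, the homogeneous system is the wave equation for $\tilde{\mathbf g}$ with first order coefficients bounded in $L^1L^\infty$. So it obeys the energy estimate and Lemma \ref{tataru}. The functions $\partial g_\lambda$ and $\tilde Nk_\lambda$ have frequency $\sim\lambda$. Duhamel's principle and Bernstein's inequality therefore give $\|u_\lambda\|_{L^q(J;L^\infty)}\lesssim\lambda^{3/2-1/q}c_\lambda$. Summing over $J$ gives the exponent $\frac32-\frac{6}{13q}$, which tends to $\frac{33}{26}$ as $q\to2$.
\end{proof}

\section{Localization}\label{sec:loc}

In this section we deduce Theorem \ref{Lp} from Theorem \ref{main}.

We first justify the use of harmonic coordinates. For admissible data obeying \eqref{small} in arbitrary coordinates, the functions $x^i+\psi^i$ are harmonic if
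\[
g^{ab}\partial_a\partial_b\psi^i=V^j(\delta^i_j+\partial_j\psi^i).
\]
The contraction principle gives a solution with $\partial\psi\in L^6$ and $\|\partial^2\psi\|_{H^{s-1}}\lesssim\epsilon_0$. Elliptic regularity gives $\partial^2\psi\in H^\infty$. The map $x+\psi$ is bi-Lipschitz, with derivative close to the identity, and such maps preserve $H^{s-1}$ because $0<s-1\leqslant1$. So the transformed data are admissible, and obey \eqref{small} up to a constant.

Next we extend data given on a ball. We use solution operators with conic support, which are due to Mao and Tao \cite{MT}; see \cite{IMOT} for the trace-free case.

\begin{lem}[Extension]\label{ext}
Let $(g,k)$ be smooth maximal vacuum data on $B_2$, and suppose that $\epsilon_1=\|g-e\|_{H^s(B_2)}+\|k\|_{H^{s-1}(B_2)}$ is small. Then there are admissible data which agree with $(g,k)$ on $B_1$ and satisfy $\|(\partial g,k)\|_{H^{s-1}(\R^3)}\lesssim\epsilon_1$.
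\end{lem}

\begin{proof}
Parametrize maximal data by $v=(h,\pi)$, where $\tr_e\pi=0$, $g=e+h$ and $k=\pi-(\tr_g\pi/\tr_ge)e$. We use the norm $\|(\partial h,\pi)\|_{H^{s-1}}$, with $h\in L^6$. The constraint map is $\Phi(v)=\Phi'v+\mathcal N(v)$, where
\[
\Phi'v=\big(\partial_i\partial_j(h-e\tr_eh)_{ij},\ \partial_i\pi_{ij}\big).
\]
By \eqref{prodlaw}, $\mathcal N$ maps a small ball into $\dot H^{-1}\cap\dot H^{s-2}$ with small Lipschitz constant.

Let $\chi$ be smooth, homogeneous of degree zero, supported in a narrow cone, and of integral one on the sphere. Then
\[
\partial_i\partial_j\big(\chi\,x^ix^j|x|^{-3}\big)=\partial_i\partial_j\partial_l\big(\tfrac12\chi\,x^ix^jx^l|x|^{-3}\big)=\delta_0 .
\]
The first identity inverts the first component of $\Phi'$. For the second component, recall that every third derivative of a vector field is a linear combination of second derivatives of its trace-free deformation tensor. Dually, $\partial^\alpha f=\dv D_\alpha f$ for $|\alpha|=3$, where $D_\alpha$ is a second order operator with values in trace-free symmetric tensors. So the second identity inverts $\partial_i\pi_{ij}$. The two kernels are homogeneous of degrees $-1$ and $-2$, smooth away from the origin, and supported in the cone.

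Take a finite partition of unity on $\{|x|\geqslant1\}$ subordinate to such cones, and apply to each piece the operator for its own cone. By Hardy's inequality the cutoffs are bounded on $\dot H^{-1}\cap\dot H^{s-2}$. We obtain a bounded right inverse $\mathcal S$ of $\Phi'$ on sources vanishing in $B_1$, and its values also vanish in $B_1$. Let $v_0$ be the given data, cut off outside $B_{3/2}$. Solve
\[
z=-\mathcal S\big(\Phi(v_0)+\mathcal N(v_0+z)-\mathcal N(v_0)\big)
\]
by contraction, and put $v=v_0+z$. Each derivative of $z$ satisfies the linearized equation with a source containing only lower derivatives of $z$. Difference quotients and induction therefore give $\partial h,\pi\in H^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lp}]
The condition on $p$ is equivalent to $s>\frac{243}{130}$. In dimension three, an $L^p$ bound on the Ricci curvature with $p>\frac32$ and the volume assumption give harmonic charts of a uniform size about every point, in which $g$ is uniformly positive and uniformly bounded in $W^{2,p}$ \cite[Theorem 5.4]{Pe}. Since $|k|^2=R$, the tensor $k$ is bounded in $L^{2p}$, and hence in $W^{1,p}$ in these charts.

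Normalize $g(0)=e$ and rescale a ball of radius $2\rho$ to $B_2$. As $p>\frac32$, the norm $\|g-e\|_{W^{2,p}}+\|k\|_{W^{1,p}}$ becomes smaller than a positive power of $\rho$. By Sobolev embedding, Lemma \ref{ext} applies for some $\rho=\rho(p,\Lambda)$. Pass to harmonic coordinates and apply Theorem \ref{main}. The domain of dependence of the image of $B_1$ contains $[0,\frac14]\times B_{1/4}$, and it embeds in the maximal development of the rescaled data \cite{CBG}. Scaling back completes the proof.
\end{proof}

\section{Inductive Estimates I}

The core of the paper is the following estimate.

\begin{thm}[Energy estimate]\label{energy}
Under the assumption \eqref{boot}, for every $m>r$,
\[
\sup_{0\leqslant t\leqslant T}\|U(t)\|_{H^m}\lesssim_m\|u(0)\|_{H^m}.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose \eqref{boot} holds on $[0,T]$. By Theorem \ref{energy} with $m=s-1$, the sequence $C\epsilon_0\lambda^{-r}$ is an envelope. Lemma \ref{strich} and \eqref{param} then give
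\[
\|u\|_{L^\infty H^r}+\|u\|_{L^2C^{-\beta}}\lesssim\epsilon_0 .
\]
This improves \eqref{boot} when $\epsilon_0\ll\epsilon$. Theorem \ref{energy} also bounds $\|u\|_{H^3}$, so Lemma \ref{classical} continues the solution past $T$. By continuity the solution exists on $[0,1]$. The stated bounds follow from Theorem \ref{energy} and Lemma \ref{lapse}.
\end{proof}

To prove Theorem \ref{energy} we must estimate the null forms in \eqref{weq} tested against $w_\lambda$. For the recursion to close, we allow an operator weight in the pairing. For a family $W(t)$ of operators on $L^2$, let $\|\partial W\|$ denote the largest of the norms of $\partial_tW$ and $[\partial_j,W]$. We say that $W\in\cW_{\nu,\mu}$ if:
\begin{enumerate}
\item its kernel is supported in $|x-y|\leqslant\nu^\gamma/\mu$;
\item it enlarges Fourier supports by a distance of at most $\nu$;
\item $\|W\|\leqslant1$ and $\|\partial W\|\leqslant\nu^{3/5}\bb(t)$.
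\end{enumerate}
This class contains the identity and is closed under adjoints.

A term $\cB(w_\nu^{\iota_1},w_\mu^{\iota_2})$ is of \emph{type I} if $\nu\leqslant\mu/K$ and $\iota_2=+$. Otherwise it is of \emph{type II}.

\begin{prop}[Trilinear estimates]\label{tri}
Let $c_\lambda$ be an envelope on an interval $I\subset[0,T]$.

\textup{(a)} Let $\cB_{II}$ be a sum of type II terms as in \eqref{weq}, with output frequency $\sim\lambda$. If $\lambda'\sim\lambda''\sim\lambda$ and $W\in\cW_{\kappa,\lambda''}$ with $\kappa\lesssim\lambda$, then
\begin{equation}\label{triII}
\Big|\int_I\langle W\cB_{II},w_{\lambda'}\rangle\,dt\Big|\lesssim\Big(\lambda^{-\delta}+\int_I\bb^2\,dt\Big)c_\lambda^2 .
\end{equation}

\textup{(b)} There is a $\nu_1=\nu_1(M)$ such that, for a type I term with $\nu\geqslant\nu_1$, for $W\in\cW_{\nu,\mu}$ and for any $\mu'\geqslant K$,
\begin{equation}\label{triI}
\Big|\int_I\langle W\cB(w_\nu^\pm,w_\mu),w_{\mu'}\rangle\,dt\Big|\lesssim\nu^{-\delta}c_\mu^2 .
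\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{energy}]
Take $M=m+1$ and
\[
c^0_\lambda=\sum_\mu\min\big((\mu/\lambda)^r,(\mu/\lambda)^M\big)\|u_\mu(0)\|_2 .
\]
Then $\sum\lambda^{2m}(c_\lambda^0)^2\lesssim\|u(0)\|_{H^m}^2$. It is enough to bound $Z(t)=\sup_\lambda\|U_\lambda(t)\|_2/c_\lambda^0$, which is finite because the solution is smooth.

The high frequencies of $\partial(N,X)$ are minor, so they gain a factor $\lambda^{-1/3}$ by \eqref{minor}. The low frequencies are bounded by $\|u\|_2$. Hence $Z\lesssim\sup_\lambda\|u_\lambda\|_2/c_\lambda^0$, and in particular $Z(0)\lesssim1$. By \eqref{rep} we then have, uniformly for all large $\nu_0\geqslant \nu_1$,
\[
Z\sim\sup_{\lambda<\nu_0}\frac{\|u_\lambda\|_2}{c_\lambda^0}+\sup_{\lambda\geqslant\nu_0}\frac{\|w_\lambda\|_2}{c_\lambda^0}.
\]

Let $I=[t_0,t_1]$ and $Z_I=\sup_IZ$, and use the envelope $c_\lambda=Z_Ic_\lambda^0$. For $\lambda<\nu_0$, \eqref{evol} gives $\|\partial_tu_\lambda\|_2\lesssim\nu_0c_\lambda$. For $\lambda\geqslant\nu_0$ we have
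\[
\frac d{dt}\|w_\lambda\|_2^2=\langle(\partial_t+iH_\lambda)w_\lambda,w_\lambda\rangle+\langle w_\lambda,(\partial_t+iH_\lambda^*)w_\lambda\rangle .
\]
Insert \eqref{weq}. The type I terms with $\nu<\nu_0$ are $O(\nu_0\bb\,c_\lambda)$ in $L^2$. To the other null forms apply Proposition \ref{tri} with $W=1$. Since $\bb\geqslant1$, we find
\[
Z_I^2\lesssim Z(t_0)^2+\Big(\nu_0^{-\delta}+\nu_0\int_I\bb^2\,dt\Big)Z_I^2 .
\]
Choose $\nu_0$ large. Then divide $[0,T]$ into a bounded number of intervals on which $\nu_0\int_I\bb^2\,dt$ is small. On each of them $Z_I\lesssim Z(t_0)$.
\end{proof}

\section{Interlude: Commutators and Division}

Let $\Xi$ be a multilinear form on a product of Lebesgue spaces, and let $z=x_i-x_j$ be the difference of two variables in its kernel. We write $f(z)\Xi$ for the form whose kernel is multiplied by $f(z)$. Modulations are isometries, so
\begin{equation}\label{wiener}
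\|f(z)\Xi\|\lesssim\|\widehat f\,\|_{L^1}\|\Xi\| .
\end{equation}
In particular, $\|z^\alpha\Xi\|\lesssim\rho^{|\alpha|}\|\Xi\|$ if the kernel is supported in $|z|\leqslant\rho$.

\begin{lem}[Commutators]\label{comm}
Suppose that $\|z^\alpha\Xi\|\leqslant\rho^{|\alpha|}\omega$ for $|\alpha|\leqslant J$, where $J\geqslant2$. Then for $R\geqslant\rho$ and any smooth bounded function $\phi$,
\[
\|(1-\varphi(z/R))\Xi\|\lesssim(\rho/R)^J\omega,\qquad\|(\phi(x_i)-\phi(x_j))\Xi\|\lesssim\rho\,\omega\|\partial\phi\|_\infty .
\]
\end{lem}

\begin{proof}
By \eqref{wiener}, the smooth dyadic piece of $\Xi$ on $|z|\sim R$ has norm $O((\rho/R)^J\omega)$. This gives the first bound. For the second we may take $\phi$ real. On the same piece, $|\phi(x_i)-\phi(x_j)|\leqslant\ell:=CR\|\partial\phi\|_\infty$. Choose $\psi\in C_c^\infty(\R)$ with $\psi(y)=y$ for $|y|\leqslant1$. On this piece,
\[
\phi(x_i)-\phi(x_j)=\frac{\ell}{2\pi}\int\widehat\psi(y)\,e^{iy\phi(x_i)/\ell}\,e^{-iy\phi(x_j)/\ell}\,dy .
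\]
Multiplication by this function therefore costs $O(\ell)$. Treat the piece $|z|\lesssim\rho$ in the same way, and sum over $R$.
\end{proof}

We record two consequences. First, let $W$ be an operator on $L^2$ satisfying the hypothesis of the lemma, and let $\ell(D)$ be of order one and adapted to $|\xi|\sim\lambda$. Writing $\ell(D)$ as an average of translations gives $\|[\ell(D),W]\|\lesssim\|\partial W\|$. Hence
\begin{equation}\label{crudecomm}
\|[\phi\,\ell(D),W]\|\lesssim\|\phi\|_\infty\|\partial W\|+\lambda\rho\,\omega\|\partial\phi\|_\infty .
\end{equation}

Second, let $a\in S_\vartheta$ be independent of $G$, and regard the output as a third slot. Multiplying the kernel by $x_i-x_j$ differentiates the symbol while the remaining frequency is held fixed. This preserves $S_\vartheta$ and gains the factor $(\vartheta\min(|\xi_i|,|\xi_j|))^{-1}$. By Lemmas \ref{mult} and \ref{comm}:
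\begin{itemize}
\item[$(**)$] Moving a factor $\phi$ from slot $i$ to slot $j$ produces an error of norm $O\big(\|\partial\phi\|_\infty\,\vartheta^{-1}\min(|\xi_i|,|\xi_j|)^{-1}\big)$.
\end{itemize}

\begin{lem}[Division by the resonance function]\label{division}
Let $\cB$ be a null form and let $\nu\leqslant\kappa\leqslant\mu$. Let $H_1,H_2,H_3$ be the operators with symbols $(\tau^{\iota_1})^{\leqslant\kappa}$, $(\tau^{\iota_2})^{\leqslant\kappa}$, $(\tau^+)^{\leqslant\kappa}$, composed with $\widetilde P_\nu$, $\widetilde P_\mu$, $\widetilde P_\lambda$ respectively. There is a symbol
\[
a\in\lambda_*^{-1}\sum_{\lambda_*^{-1/5}\lesssim\vartheta\leqslant1}S_\vartheta\qquad(\vartheta\text{ dyadic})
\]
such that the operator $\cA$ with symbol $a^{\leqslant\kappa}$ satisfies
\begin{equation}\label{homological}
\big\|\cA(H_1\cdot,\cdot)+\cA(\cdot,H_2\cdot)-H_3\cA-\cB\big\|\lesssim\lambda_*^{-2/5}+\lambda_*^{-4/5}\kappa^\beta\bb .
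\end{equation}
If $\nu\leqslant\mu/K$ and $\iota_2=-$, then $a\in\mu^{-1}S$, and the right side may be replaced by $\nu^{\beta-1}\bb$.
\end{lem}

\begin{proof}
There are two nonresonant cases: $\nu\leqslant\mu/K$ with $\iota_2=-$, and $\lambda\leqslant\mu/K$ with $\iota_1=\iota_2$. In both, $|\Omega|\sim\mu$, and we take $a=n/\Omega\in\mu^{-1}S$.

In all other cases $\Omega\in\lambda_*S$ on the support of $n$. Heron's formula gives
\[
\prod_{\pm,\pm}\big(\pm|\xi_1|_g\pm|\xi_2|_g-|\xi_3|_g\big)=-4|\xi_1\wedge\xi_2|_g^2=-\lambda_*^2\mu^2\,q_g(\Theta),
\]
where $q_g$ is a positive definite quadratic form. Two of the four factors lie in $\lambda_*S$, and $\Omega/N$ is one of these two. The other two lie in $\mu S$. Thus $\Omega^{-1}\in\lambda_*^{-1}q_g(\Theta)^{-1}S$. With $\theta=\lambda_*^{-1/5}$, put
\[
a=\nu^{-1}n^0+\big(1-\varphi(\Theta/\theta)\big)\,\Omega^{-1}\textstyle\sum\Theta_i\Theta_jn^{ij}.
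\]
A dyadic decomposition in $|\Theta|$ shows that $a$ lies in the stated class. Also $n-\Omega a\in\theta^2S_\theta$, which accounts for the first term in \eqref{homological}.

Now expand $a$ and $\tau^\pm$ in $G$. Consider one term $\psi(x)a_0$ of $a^{\leqslant\kappa}$, with $a_0\in\lambda_*^{-1}S_\vartheta$, and one term $\phi(x)\ell_j(D)$ of $H_j$, with the same $\phi$ for $j=1,2,3$. Both $\|\partial\phi\|_\infty$ and $\|\partial\psi\|_\infty$ are $O(\kappa^\beta\bb)$. We claim that $\phi$ and $\psi$ can be moved to the left with an error $O(\lambda_*^{-1}\vartheta^{-1}\kappa^\beta\bb)$. The commutator $[\ell_3(D),\psi]$ is acceptable.

If $\lambda>\mu/K$, apply $(**)$ to move $\phi$ from slots 1 and 2 to the output. The gains $\nu^{-1}$ and $\mu^{-1}$ compensate for the sizes of $\ell_1$ and $\ell_2$.

If $\lambda\leqslant\mu/K$, then $\nu\sim\mu$. First move $\phi$ from slot 1 to slot 2, and commute it with $\ell_2(D)$. The first two terms in \eqref{homological} then combine to the symbol $(\ell_1+\ell_2)a_0$ acting on $(f_1,\phi f_2)$. This symbol lies in $S_\vartheta$. Indeed, if $\iota_1=-\iota_2$ then $\ell_1(\xi_1)+\ell_2(\xi_2)\in\lambda S$, and if $\iota_1=\iota_2$ then $a_0\in\mu^{-1}S$. So $(**)$ moves $\phi$ to the output with the claimed error.

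Summing these errors over $\vartheta\gtrsim\theta$ gives the second term in \eqref{homological}. We are left with $\phi\psi$ times the symbol $(\ell_1+\ell_2-\ell_3)a_0$, which lies in $S_\vartheta$ in every case. Removing the truncations from all coefficients, including those of $\cB$, costs $O(\nu^{\beta-1}\bb)$ for each $\vartheta$, which is acceptable. The terms then add up to $\Omega a$. In the first nonresonant case $n=\Omega a$ and the commutator errors are $O(\mu^{-1}\kappa^\beta\bb)$. This gives the last assertion.
\end{proof}

\section{Inductive Estimates II: The Trilinear Estimates}

It remains to prove Proposition \ref{tri}. We begin with the terms for which one integration by parts in time is enough.

\begin{proof}[Proof of estimate \eqref{triII}]
For each term apply Lemma \ref{division} with $\kappa=\mu$, and put $v=i\cA(w_\nu^{\iota_1},w_\mu^{\iota_2})$. By \eqref{homological} and \eqref{crude},
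\[
(\partial_t+iH_\lambda)v=\cB(w_\nu^{\iota_1},w_\mu^{\iota_2})+f .
\]
The error $f$ collects the error in \eqref{homological}, the time derivatives of the coefficients of $\cA$, the errors in \eqref{crude}, and the term $(H_\lambda-H_3)v$, which is $O(\lambda^\beta\bb\|v\|_2)$.

Suppose $\nu\leqslant\mu/K$, so that $\iota_2=-$ and $\mu\sim\lambda$. We estimate the first input in $L^\infty$ and use \eqref{minor}. This gives
\[
\|v\|_2\lesssim\lambda^{-1}d_\nu c_\lambda,\qquad\|f\|_2\lesssim(\nu^{2\beta-1}+\nu/\lambda)\bb^2c_\lambda .
\]
Suppose instead that $\nu>\mu/K$. Then $\lambda_*\sim\lambda$, and $\cA$ has norm $O(\lambda^{\delta-1})$. We always estimate the error in \eqref{crude} in $L^2$ and the other input in $L^\infty$. This gives
\[
\|v\|_2\lesssim\lambda^{\delta-1}d_\mu c_\mu,\qquad\|f\|_2\lesssim(\lambda^{-2/5}\mu^\beta+\lambda^{-4/5}\mu^{2\beta})\bb^2c_\mu .
\]
These bounds can be summed over $\mu\gtrsim\lambda$ because $r>\frac45>2\beta$. Adding all the terms, we obtain
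\[
\cB_{II}=(\partial_t+iH_\lambda)v-f,\qquad\|v\|_2\lesssim\lambda^{\delta-1}d_\lambda c_\lambda,\qquad\|f\|_2\lesssim\bb^2c_\lambda .
\]
Now
\begin{multline*}
\langle W(\partial_t+iH_\lambda)v,w_{\lambda'}\rangle=\frac d{dt}\langle Wv,w_{\lambda'}\rangle-\langle Wv,(\partial_t+iH_\lambda^*)w_{\lambda'}\rangle\\
-\langle(\partial_tW+i[H_\lambda,W])v,w_{\lambda'}\rangle .
\end{multline*}
The boundary terms are $O(\lambda^{\delta-1/3}c_\lambda^2)$. By \eqref{crude}, $\|(\partial_t+iH_\lambda^*)w_{\lambda'}\|_2\lesssim\lambda^\beta\bb\,c_\lambda$. By \eqref{crudecomm} and $\gamma+\beta<\frac35$, we have $\|\partial_tW+i[H_\lambda,W]\|\lesssim\lambda^{3/5}\bb$. So the last two terms are $O(\lambda^{3/5+\delta+\beta-1}\bb^2c_\lambda^2)$, and the exponent equals $-9\delta$.
\end{proof}

For the $Low\times High$ terms, one integration by parts is not enough. The equation for the high frequency factor contains coefficients of every frequency $\nu'$ between $\nu$ and $\mu$, and these contribute $\nu'^{\beta}$. The point is that their contributions again have the form \eqref{triI}.

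\begin{proof}[Proof of estimate \eqref{triI}]
Let $\mathcal M(\nu)$ be the supremum of the left side of \eqref{triI} divided by $c_\mu^2$. The supremum is over all $\mu\geqslant K\nu$, all $\mu'$, all $W\in\cW_{\nu,\mu}$, and all null forms whose symbols in \eqref{null} have a fixed large number of derivatives, depending on $\delta$ and $M$, bounded by one. By Fourier support only $\frac14\leqslant\mu'/\mu\leqslant4$ contributes. We have $\mathcal M(\nu)\lesssim\sup_I\|w_\nu\|_\infty$, so $\sum\mathcal M(\nu)$ is finite for a smooth solution. We will show that
\begin{equation}\label{recursion}
\mathcal M(\nu)\lesssim\nu^{-\delta}\Big(1+\sum_{\nu'>K\nu}\mathcal M(\nu')\Big).
\end{equation}
Summing this over $\nu\geqslant\nu_1$, with $\nu_1$ large, gives $\sum_{\nu\geqslant\nu_1}\mathcal M(\nu)\lesssim1$. Then \eqref{recursion} implies \eqref{triI}.

\emph{Step 1: The corrector.} Apply Lemma \ref{division} with $\kappa=\nu$ and $\lambda=\mu$. Define operators on $L^2$ by
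\[
B=\cB(w_\nu^\pm,\cdot),\qquad A=i\cA(w_\nu^\pm,\cdot).
\]
Write $H_\mu=H^{\leqslant\nu}+\sum_{\nu<\nu'\leqslant\mu/K}H^{\nu'}$ according to the frequency of the coefficients. We have
\[
\|A\|\lesssim\nu^{\delta-1}d_\nu,\qquad\|\partial A\|\lesssim\nu^{\delta+\beta}\bb .
\]
Use \eqref{homological}, and the $L^\infty$ bound for the error in \eqref{crude}. This gives
\[
\|\partial_tA+i[H^{\leqslant\nu},A]-B\|\lesssim\big(\nu^{\beta-2/5}+\nu^{2\beta-4/5}+\nu^{-\delta}\big)\bb^2\lesssim\nu^{-\delta}\bb^2 .
\]

Let $z=x-y$ and $\rho=\nu^\gamma/\mu$. Each factor of $z$ applied to $A$, $\partial_tA$ or $[\partial_j,A]$ improves the above bounds by $\nu^{1/5}/\mu=\nu^{-\delta}\rho$. Let $A'=\varphi(z/\rho)A$. By Lemma \ref{comm} with $J$ large,
\[
\|z^\alpha(A-A')\|\lesssim\nu^{-2}\mu^{-|\alpha|}\quad(|\alpha|\leqslant2),\qquad\|\partial(A-A')\|\lesssim\nu^{-2}\bb .
\]
By \eqref{crudecomm}, the three bounds for $A$ therefore hold for $A'$ as well. Put $E=WA'$. Again by \eqref{crudecomm}, $\|\partial_tW+i[H^{\leqslant\nu},W]\|\lesssim\nu^{3/5}\bb$. Hence
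\begin{gather}
\|E\|\lesssim\nu^{\delta-1}d_\nu,\qquad\|\partial E\|\lesssim\nu^{2/5-9\delta}\bb,\label{Ebounds}\\
\|\partial_tE+i[H^{\leqslant\nu},E]-WB\|\lesssim\nu^{-\delta}\bb^2 .\label{Eeq}
\end{gather}

The kernel of $E$ is supported in $|z|\leqslant3\rho$, and $E$ enlarges Fourier supports by at most $6\nu$. The operators $E_j=\mu z_jE$ obey \eqref{Ebounds} with an extra factor $\nu^\gamma$. Since $d_\nu\leqslant\nu^{2/3}$ and $\gamma+2\delta<\frac13$, we conclude that
\begin{equation}\label{newweights}
E,\ E_j\in C\nu^{-\delta}\,\cW_{\nu',\mu''}\qquad\text{for }\nu'\geqslant K\nu,\ \ \mu''\leqslant16\mu .
\end{equation}
By \eqref{wiener}, the same holds for $f(z)E$ and $f(z)E_j$ whenever $\|\widehat f\,\|_{L^1}\lesssim1$.

\emph{Step 2: Integration by parts.} Put $F=(\partial_t+iH_\mu)w_\mu$ and $F'=(\partial_t+iH_\mu^*)w_{\mu'}$. Then
\[
\frac d{dt}\langle Ew_\mu,w_{\mu'}\rangle=\langle(\partial_tE+i[H_\mu,E])w_\mu,w_{\mu'}\rangle+\langle EF,w_{\mu'}\rangle+\langle w_\mu,E^*F'\rangle .
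\]
By \eqref{Ebounds} and \eqref{Eeq}, the integral we want to estimate is bounded by $O(\nu^{-\delta}c_\mu^2)$ plus the absolute values of the time integrals of
\begin{equation}\label{three}
\langle EF,w_{\mu'}\rangle,\qquad\langle E^*F',w_\mu\rangle,\qquad\sum_{\nu<\nu'\leqslant\mu/K}\langle[H^{\nu'},E]w_\mu,w_{\mu'}\rangle .
\end{equation}

Expand $F$ and $F'$ by \eqref{weq}. The remainders contribute $O(\nu^{-\delta}c_\mu^2)$. So do the type II terms, by \eqref{triII} and \eqref{newweights}. The type I terms with low frequency $\nu'\leqslant K\nu$ are bounded at each time by
\[
\|E\|\,\nu^\beta\bb\,c_\mu^2\lesssim\nu^{\delta+2\beta-1}\bb^2c_\mu^2 .
\]
By \eqref{newweights}, a type I term with $\nu'>K\nu$ contributes $O(\nu^{-\delta}\mathcal M(\nu')c_\mu^2)$. Thus the first two expressions in \eqref{three} are consistent with \eqref{recursion}.

\emph{Step 3: The commutator.} For $\nu'\leqslant K\nu$, \eqref{crudecomm} and \eqref{Ebounds} give
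\[
\|[H^{\nu'},E]\|\lesssim\big(\nu^{\beta-3/5}+\nu^{\gamma+\delta+2\beta-1}\big)\bb^2\lesssim\nu^{-\delta}\bb^2 .
\]
For $\nu'>K\nu$, split $E=E^{near}+E^{far}$ with $E^{near}=\varphi(\nu'z)E$. The functions $f_j(z)=(1-\varphi(z))z_j/|z|^2$ have integrable Fourier transforms, and
\[
E^{far}=\frac{\nu'}{\mu}\sum_jf_j(\nu'z)E_j .
\]
So $\langle[H^{\nu'},E^{far}]w_\mu,w_{\mu'}\rangle$ is a sum of terms
\begin{equation}\label{final}
\big\langle W'\,\tfrac{\nu'}{\mu}H^{\nu'}w_\mu,\,w_{\mu'}\big\rangle,\qquad\big\langle w_\mu,\,W'\,\tfrac{\nu'}{\mu}(H^{\nu'})^*w_{\mu'}\big\rangle ,
\end{equation}
with weights $W'$ as in \eqref{newweights}.

For the near part write $H^{\nu'}=\sum_n\phi_n\ell_n(D)$, where $\phi_n$ has frequency $\nu'$. The terms $\phi_n[\ell_n(D),E^{near}]$ have total norm $O(\nu'^{\beta-1}\nu^{2/5}\bb^2)$, and this sums over $\nu'$ to $O(\nu^{-1/5}\bb^2)$. The operator $[\phi_n,E^{near}]$ has kernel $(\phi_n(x)-\phi_n(y))\varphi(\nu'z)E(x,y)$. A Fourier series in $\eta$ gives, for $|\eta|\leqslant2$,
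\[
\varphi(z)(e^{iz\cdot\eta}-1)=\sum_{j,l}z_jf_{jl}(z)\psi_l(\eta).
\]
Here the $\psi_l$ are smooth with polynomially growing derivatives, and $\|\widehat{f_{jl}}\|_{L^1}$ decays rapidly in $l$. Therefore
\[
\sum_n[\phi_n,E^{near}]\ell_n(D)=\sum_{j,l}\big(f_{jl}(\nu'z)E_j\big)\,\frac{\nu'}{\mu}\sum_n\big(\psi_l(D/\nu')\phi_n\big)\ell_n(D).
\]
This is a rapidly convergent sum of terms of the first kind in \eqref{final}, with the multiplier $\psi_l(D/\nu')$ applied to the coefficients of $H^{\nu'}$.

The symbol $\tau^+$ depends on $g$ only through $|\xi|_g$. By Lemma \ref{coefnull}, each of the operators $\frac{\nu'}{\mu}H^{\nu'}$ and $\frac{\nu'}{\mu}(H^{\nu'})^*$, with or without $\psi_l$, equals $\sum_\pm\cB^\pm(w_{\nu'}^\pm,\cdot)$ up to an error of norm $O(\nu'^{-2\delta}\bb^2)$. These errors sum to $O(\nu^{-\delta}\bb^2)$. The null forms are of type I, except for at most two values of $\nu'$ near $\mu/K$, where we use \eqref{triII}. By \eqref{newweights}, each type I term contributes $O(\nu^{-\delta}\mathcal M(\nu')c_\mu^2)$.

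This proves \eqref{recursion}, and completes the proofs of Proposition \ref{tri} and of Theorems \ref{energy}, \ref{main} and \ref{Lp}.
\end{proof}

\end{document}
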